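\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\wh}{\widehat}
\newcommand{\sG}{{}^{*}G}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\red}{\operatorname{red}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title[Asymptotic cones of right-angled Artin groups]{Classification of the asymptotic cones of right-angled Artin groups}
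\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the asymptotic cones of all right-angled Artin groups (RAAGs). To a finite graph $\Ga$ we associate an explicit finite graph $\wh\Ga$, and we prove that three conditions are equivalent: $G(\Ga)$ and $G(\La)$ have homeomorphic asymptotic cones; all asymptotic cones of the two groups are isometric; the extension graphs of $\wh\Ga$ and $\wh\La$ are isomorphic. We also give an algorithm which decides whether two extension graphs are isomorphic, so the classification is effective. Nothing is assumed about dimensions or outer automorphism groups, and the continuum hypothesis is not used. It follows that RAAGs with finite outer automorphism group are distinguished from each other by the topology of their cones, while some one-ended transvection-free RAAGs have isometric cones without being quasi-isometric.

\smallskip
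\noindent\textbf{AMS classification numbers}. 20F65, 20F69, 20F10, 03C20
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivation and Background}
Let $G$ be a group with a word metric $d$. A non-principal ultrafilter $\omega$ on $\N$ and a sequence $\lambda_n\to\infty$ determine an \emph{asymptotic cone} of $G$, namely the ultralimit of the spaces $(G,d/\lambda_n)$. A quasi-isometry induces a homeomorphism of cones, and many rigidity theorems begin with an analysis of this homeomorphism. How far such an analysis can go depends on how much the cone remembers. There are two extremes.
\begin{itemize}
\item All cones of all non-elementary hyperbolic groups are isometric to the same $\R$-tree \cite{DP}.
\item The cones of irreducible symmetric spaces of higher rank are Euclidean buildings, and every homeomorphism between them is a homothety \cite{KL}.
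\end{itemize}
The cone may also depend on $\omega$ \cite{TV}. For uniform lattices in $SL(3,\R)$, whether it does so is governed by the continuum hypothesis \cite{KSTT}.

The right-angled Artin group (RAAG) $G(\Ga)$ of a simplicial graph $\Ga$ is generated by the vertices of $\Ga$, subject to the relations that adjacent vertices commute. Both flexibility and rigidity occur among these groups. All trees of diameter at least $3$ give quasi-isometric RAAGs \cite{BN}, while quasi-isometric RAAGs with finite outer automorphism groups are isomorphic \cite{BKS,H1}. Huang \cite{H2} extended the rigidity results to two classes with infinite outer automorphism groups, with the aim of understanding the transition between these behaviours. Margolis \cite{Mar} treated many RAAGs which split over $\Z$, and Bader, Bensaid and Petyt \cite{BBP} have studied quasi-isometric embeddings. The main invariant in \cite{H1,H2} is the \emph{extension graph} $\Ga^e$ of Kim and Koberda \cite{KK}. Its vertices are the conjugates of the standard generators, two of them being adjacent when they commute.

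Concerning the cones themselves, Behrstock and Charney \cite{BC} determined when they have cut points. Casals-Ruiz, Hagen and Kazachkov \cite{CHK} proved that the cone of a RAAG, and of many other hierarchically hyperbolic groups, is unique up to bi-Lipschitz equivalence. Different groups were shown to have bi-Lipschitz cones in the settings of tree-graded spaces \cite{OS} and graph manifolds \cite{Sis}. In this paper we determine exactly when two RAAGs have the same cone.

\subsection{Main results and open questions}
A non-empty set of vertices of a graph is \emph{irreducible} if the subgraph it spans is not a non-trivial join.

\begin{definition}\label{def:completion}
The \emph{completion} $\wh\Ga$ of a finite graph $\Ga$ has one vertex for each irreducible subset of $\Ga$. Two subsets $S,T$ are adjacent if every vertex of $S$ is adjacent to every vertex of $T$.
\end{definition}

The singletons span a copy of $\Ga$ in $\wh\Ga$. If $\Ga$ is a pentagon, then $\wh\Ga$ is obtained by attaching a leaf to each vertex and adding some isolated vertices. RAAGs always carry their standard word metrics.

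\begin{thm}[=Theorems \ref{thm:rigid} and \ref{thm:flex}]\label{thm:main}
For finite graphs $\Ga$ and $\La$ the following are equivalent.
\begin{enumerate}
\item Some asymptotic cone of $G(\Ga)$ is homeomorphic to some asymptotic cone of $G(\La)$.
\item Every asymptotic cone of $G(\Ga)$ is isometric to every asymptotic cone of $G(\La)$.
\item The extension graphs $\wh\Ga^e$ and $\wh\La^e$ are isomorphic.
\end{enumerate}
\end{thm}

So the topological, bi-Lipschitz and isometric classifications of these cones agree. Taking $\Ga=\La$ shows that the cone of a RAAG is unique up to isometry. Condition (3) concerns infinite graphs, but it can be tested.

\begin{thm}[=Theorem \ref{thm:algorithm}]\label{thm:decide}
There is an algorithm which, given finite graphs $\Delta$ and $\Delta'$, decides whether their extension graphs are isomorphic.
\end{thm}

Casals-Ruiz \cite{CR} had earlier shown that one can decide whether a given finite graph embeds in an extension graph.

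\begin{cor}
There is an algorithm which decides whether two RAAGs have homeomorphic asymptotic cones.
\end{cor}

The invariant simplifies for the classes introduced in \cite{H2}. A connected graph $\Ga$ has \emph{weak type II} if $lk(v)\cap lk(w)$ does not separate $\Ga$ whenever $d(v,w)=2$. It has \emph{weak type I} if moreover no closed star separates it. Every RAAG with finite outer automorphism group has weak type I.

\begin{cor}\label{cor:types}
Let $\Ga$ and $\La$ be finite graphs.
\begin{enumerate}
\item If $\Ga^e\cong\La^e$, then $G(\Ga)$ and $G(\La)$ have isometric cones.
\item If both graphs have weak type II, then the cones are homeomorphic if and only if $\Ga^e\cong\La^e$.
\item If both graphs have weak type I, then the cones are homeomorphic if and only if $\Ga\cong\La$.
\end{enumerate}
\end{cor}

Part (3) strengthens \cite[Theorem 1.2]{H2}, where the groups are assumed to be quasi-isometric. Part (1) shows that the other invariants of \cite{H2}, the stretch factors, are not detected by the cones; see Example \ref{ex:stretch}. In particular, Theorem \ref{thm:main} gives a computable quasi-isometry invariant of all RAAGs, but this invariant is not complete for quasi-isometry.

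\begin{que}
If two right-angled Coxeter groups have homeomorphic asymptotic cones, are the cones isometric?
\end{que}

\begin{que}
What is the complexity of the problem in Theorem \ref{thm:decide}? The bounds coming from our proof are very large.
\end{que}

\subsection{Comments on the Proof}
The completion appears because the ultrapower of $G(\Ga)$ contains, for each irreducible $S$, elements supported in $S$ which are not finite products of elements of smaller support. Such an element behaves like a new generator. We express this by a back-and-forth argument, which adapts the analysis of right-angled buildings by Baudisch, Martin-Pizarro and Ziegler \cite{BMZ}.

\subsubsection{From the topology to the graph}
As in \cite{KL,BKMM,Bow18}, we use local homology to locate embedded manifolds in the cone. We must treat maximal flats of every dimension, including those which do not branch in all directions. A counting argument shows that homeomorphisms preserve them. We then characterize topologically the flats along which the branching is constant, and read off $\wh\Ga^e$ from the way these flats intersect.

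\subsubsection{From the graph to the metric}
We cut the cone along a discrete family of walls with spacing $\varepsilon$. The result can be compared with the infinitely generated RAAG $G(\wh\Ga^e)$. It follows that the theory of the cone, in continuous logic, depends only on $\wh\Ga^e$ and is stable. An argument of Farah, Hart and Sherman \cite{FHS} then produces exact isometries.

\subsubsection{The algorithm}
We show that a computable number of rounds of a back-and-forth game determines the isomorphism type of an extension graph. A win in this game is certified by a finite chain of graphs of computable size.

\subsection{Organization of the Paper}
Section \ref{sec:prelim} contains background, and Section \ref{sec:charts} relates the completion to the ultrapower. Sections \ref{sec:rigid} and \ref{sec:flex} prove $(1)\Rightarrow(3)$ and $(3)\Rightarrow(2)$ of Theorem \ref{thm:main}; the implication $(2)\Rightarrow(1)$ is trivial. Section \ref{sec:algorithm} proves Theorem \ref{thm:decide} and uses only Section \ref{sec:prelim}. Corollary \ref{cor:types} is proved in Section \ref{sec:consequences}.

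\subsection{Index of notation}
\begin{itemize}
\item $S^\perp$, $[x,y]$, $\pi_C$: common neighbours, intervals, gate maps (Section \ref{subsec:notation}).
\item $G_S$, $P_v$, $h_v$: standard subgroups, parallel sets, heights (Section \ref{subsec:raag}).
\item $\sG\supset M\supset M_0$ and $X=M/M_0$: the ultrapower and the cone (Section \ref{subsec:cones}).
\item $\wh G$, $t_S$, $\wh T$: the RAAG of $\wh\Ga$, its generators, the irreducible subsets of $T$ (Section \ref{subsec:charts}).
\item $\D(H)$, $\red$: the graph of parabolic subgroups, reduced graphs (Section \ref{subsec:parabolic}).
\item $U(\gamma)$, $S(\gamma)$, $\Sigma_x$: the support and type of an arc, the complex of directions (Section \ref{subsec:supports}).
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}\label{subsec:notation}
Graphs are simplicial and non-empty, and a set of vertices is identified with the full subgraph it spans. We write $S^\perp$ for the set of vertices adjacent to all vertices of $S$, and put $lk(v)=\{v\}^\perp$ and $St(v)=lk(v)\cup\{v\}$.

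In a median algebra, $[x,y]$ is the interval between $x$ and $y$, and convexity refers to these intervals. The gate map to a gated subset $C$ is denoted by $\pi_C$. Finitely many convex sets which meet pairwise have a common point (Helly's property). Homology has coefficients in $\Z/2$.

Two structures are \emph{partially isomorphic} if there is a back-and-forth system between them. This relation is transitive, it is preserved by first-order interpretations, and for countable structures it implies isomorphism.

\subsection{Basics about RAAGs}\label{subsec:raag}
Let $\Ga$ be finite and let $G=G(\Ga)$. Then $G$ is the vertex set of a CAT(0) cube complex whose hyperplanes are labelled by vertices of $\Ga$, and crossing hyperplanes have adjacent labels. Let $G_S$ be the subgroup generated by $S\subset\Ga$. We call $xG_S$ a \emph{standard coset of type $S$}; it is convex. The \emph{support} of an element is the set of generators in its reduced words. Two convex sets are \emph{parallel} if the same hyperplanes cross them. The following facts are standard; see \cite[Sections 2.2 and 2.3]{H2}.

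\begin{lem}\label{lem:gates}
\begin{enumerate}
\item If $C,C'\subset G$ are convex, then $\pi_C(C')$ is convex and is crossed by exactly those hyperplanes which cross both $C$ and $C'$. If $a,b\in\pi_C(C')$ and $S$ is the support of $a^{-1}b$, then $\pi_{C'}(a)=ak$ and $\pi_{C'}(b)=bk$ for some $k\in G_{S^\perp}$.
\item If $R,R'$ are standard cosets of types $S,S'$, then $\pi_R(R')$ is a standard coset whose type lies in $S\cap S'$ and whose stabilizer is $\Stab(R)\cap\Stab(R')$. The standard cosets parallel to $xG_S$ are the $xkG_S$ with $k\in G_{S^\perp}$.
\end{enumerate}
\end{lem}

Let $v=gsg^{-1}$ be a vertex of $\Ga^e$ with \emph{label} $s\in\Ga$. Put $P_v=gG_{St(s)}$. The stabilizer of $P_v$ is the centralizer of $v$. The cosets $x\langle s\rangle\subset P_v$ are the \emph{lines of $v$}, and the hyperplanes crossing them are the \emph{hyperplanes of $v$}. The gate map to a line of $v$ gives the \emph{height} $h_v:G\to\Z$, normalized by $h_v(1)=0$ and $h_v(vx)=h_v(x)+1$.

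A hyperplane of $v$ crosses $P_u$ if and only if $u\in St(v)$, and in this case $P_u$ meets $P_v$. Thus for $u\notin St(v)$ the function $h_v$ has a constant value $h_v(u)$ on $P_u$. This value depends only on the component of $\Ga^e\setminus St(v)$ containing $u$. Following \cite{H2}, we call these components \emph{$v$-branches}. Conjugation by $v$ fixes $St(v)$ pointwise and raises the height of each $v$-branch by one.

\begin{lem}\label{lem:blocks}
Let $R$ be a standard coset of irreducible type $S$. Consider a geodesic in $R$ which is a concatenation of blocks, each of support $S$.
\begin{enumerate}
\item Hyperplanes dual to blocks which are at least $|S|$ apart are disjoint.
\item Let $R'$ be a standard coset which is crossed by all hyperplanes of one block, or by hyperplanes of two blocks at least $2|S|$ apart. Then $\pi_R(R')=R$.
\end{enumerate}
\end{lem}

\begin{proof}
The complement graph of $S$ is connected. So we can join the two hyperplanes in (1) by a sequence with one hyperplane from each intermediate block, in which consecutive labels are equal or non-adjacent. Consecutive terms are then nested, and (1) follows. In the first case of (2), the type of $\pi_R(R')$ contains $S$. The second case reduces to the first, since by (1) a whole block is nested between the two hyperplanes.
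\end{proof}

\subsection{Asymptotic cones}\label{subsec:cones}
Fix $\omega$ and $\lambda=(\lambda_n)$. Let $\sG$ be the ultrapower of $G$. Hyperplanes, medians, gates and the facts above transfer to $\sG$. A nonstandard integer $(k_n)$ is \emph{negligible} if $\lim_\omega k_n/\lambda_n=0$. Put $d_\lambda(x,y)=\lim_\omega d(x_n,y_n)/\lambda_n$ and
\[
M=\{x\in\sG: d_\lambda(1,x)<\infty\},\qquad M_0=\{x\in\sG:d_\lambda(1,x)=0\}.
\]
These are convex subgroups. The cone is $X=M/M_0$, and $M$ acts transitively on it by isometries. For $H\in\{M_0,M,\sG\}$, let $H_S$ be the intersection of $H$ with the ultrapower of $G_S$. The standard cosets of $H$ are the sets $xH_S$ with $x\in H$.

The cone is a complete geodesic median space of finite rank. We use three facts about it.
\begin{itemize}
\item Non-empty convex subsets are contractible. Indeed, the limit of the CAT(0) metrics is a bi-Lipschitz equivalent CAT(0) metric whose geodesics stay in intervals.
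\item Passing to the convex hull increases diameters by at most a fixed factor \cite[Section 6]{Bow13}.
\item Every finite subset lies in the vertex set of a finite CAT(0) cube complex $\Upsilon$, embedded isometrically in $X$ for an $\ell^1$-metric with suitable edge lengths \cite[Section 3]{Bow18}. To build $\Upsilon$, one takes the finite median subalgebra generated by the subset and chooses one geodesic for each parallel class of its edges.
\end{itemize}

For irreducible $S$, let $u_S$ be the product of the elements of $S$ in some fixed order. The \emph{$S$-path} through $x\in M$ is the geodesic edge path through the points $xu_S^k\in M$, where $k$ ranges over nonstandard integers.

\begin{lem}\label{lem:paths}
Let $x\in M$ and $R=xM_S$, with $S$ irreducible.
\begin{enumerate}
\item The image in $X$ of an $S$-path is a convex isometric copy of $\R$.
\item A standard coset $R'$ with $\pi_R(R')\ne R$ is crossed by a uniformly bounded number of hyperplanes of any $S$-path in $R$.
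\item Suppose $|S|\ge2$ and $F\subset M$ is finite. For some $x'\in xG_S$, only finitely many hyperplanes of the $S$-path through $x'$ separate points of $F$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:blocks} (1), the interval between two points of the path stays at bounded distance from the path. This gives (1), and Lemma \ref{lem:blocks} (2) gives (2). For (3), take $s\in S$ and $v=xsx^{-1}$. Since $S\not\subset St(s)$, part (2) applies to $P_v$, so $h_v$ has bounded variation along each $S$-path in $R$. Choose $x'=xs^j$ such that the values of $h_v$ on the path through $x'$ avoid $h_v(F)$. A hyperplane of this path which does not cross $P_v$ bounds a halfspace disjoint from $P_v$. The function $h_v$ is constant on this halfspace, so the halfspace misses $F$.
\end{proof}

\section{The completion and the ultrapower}\label{sec:charts}

\subsection{Charts}\label{subsec:charts}
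Throughout this section $H$ is one of $M_0$, $M$ and $\sG$. Let $\wh G=G(\wh\Ga)$, and let $t_S$ be its generator corresponding to $S$. For $T\subset\Ga$, let $\wh T\subset\wh\Ga$ be the set of irreducible subsets of $T$. The link of $S$ in $\wh\Ga$ is $\wh{S^\perp}$, and $\wh{S\cup S^\perp}$ is the join of $\wh S$ and $\wh{S^\perp}$.

A \emph{lower set} is a subset $D\subset\wh\Ga$ which is closed under taking irreducible subsets. Let $H_D$ be the group of finite products of elements of the $H_S$ with $S\in D$. Then $H_{\wh T}=H_T$. For irreducible $S$, we write $H_{<S}$ for the group associated with $\wh S\setminus\{S\}$. It contains $H_T$ for every $T\subsetneq S$, and it is trivial if $|S|=1$.

\begin{definition}
A \emph{chart} is a map $f:C\to H$ on a finite non-empty convex set $C\subset\wh G$ such that, for all $c,c'\in C$ and all lower sets $D$,
\[
c^{-1}c'\in\wh G_D\iff f(c)^{-1}f(c')\in H_D .
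\]
Let $c_0\in C$ and let $S$ be irreducible. A point $y\in f(c_0)H_S$ is \emph{generic} if it does not lie in $f(C)H_{<S}$.
\end{definition}

Generic points exist, even at negligible distance from $f(c_0)$. Indeed, if $k$ is infinite and negligible, then Lemma \ref{lem:paths} (2) shows that the elements $u_S^{jk}$, $j\in\N$, lie in distinct cosets of $H_{<S}$.

\begin{lem}\label{lem:project}
Let $f$ be a chart and let $R=f(c_0)H_S$. If $b\in C$ and $f(b)$ lies in a standard coset parallel to $R$, then $\pi_Rf(b)\in f(C)$.
\end{lem}

\begin{proof}
We have $f(b)\in f(c_0)H_{S\cup S^\perp}$, so $b=c_0ak$ with $a\in\wh G_{\wh S}$ and $k\in\wh G_{\wh{S^\perp}}$. The point $b'=c_0a$ lies in $[c_0,b]\subset C$. Now $f(b')\in R$ and $f(b)\in f(b')H_{S^\perp}$, so $\pi_Rf(b)=f(b')$.
\end{proof}

The line $c_0\langle t_S\rangle$ meets $C$ in a segment. Let $c_0t_S^k$ be either of the two points of the line just outside this segment, and put
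\[
C_0=C\cap c_0\wh G_{\wh{S^\perp}},\qquad C'=C\cup C_0t_S^k .
\]
Then $C'$ is convex. Any edge leaving $C$ can be absorbed by such a step.

\begin{lem}\label{lem:attach}
Let $y=f(c_0)g$ be generic, where $g\in H_S$. Then the formula $f(ct_S^k)=f(c)g$ for $c\in C_0$ extends $f$ to a chart on $C'$.
\end{lem}

We say that this chart is obtained by \emph{attaching $y$ at $c_0$}.

\begin{proof}
We have $f(C_0)\subset f(c_0)H_{S^\perp}$, and $g$ commutes with $H_{S^\perp}$. So the condition holds for pairs of new points. Take $c\in C_0$, $c'\in C$ and a lower set $D$. If $S\in D$, the condition for $ct_S^k$ and $c'$ reduces to the condition for $c$ and $c'$.

Suppose $S\notin D$. A hyperplane labelled $S$ separates $ct_S^k$ from $c'$, so we must show that $f(c')\notin f(c)gH_D$. Assume the contrary. Let $R=f(c_0)H_S$, and write $\sim$ for the relation of lying in the same left coset of $H_{<S}$. If $T\not\supset S$, then right multiplication by an element of $H_T$ does not change the $\sim$-class of the gate in $R$, by Lemma \ref{lem:gates} (2). No member of $D$ contains $S$, hence
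\[
y=\pi_R(f(c)g)\sim\pi_Rf(c').
\]

On the other hand $f(c)^{-1}f(c')\in H_{D\cup\wh S}$, so a geodesic in $C$ from $c$ to $c'$ has its labels in $D\cup\wh S$. We claim that for each vertex $b$ of this geodesic, $\pi_Rf(b)$ is $\sim$-equivalent to a point of $f(C)$. At the start, $\pi_Rf(c)=f(c_0)$. The class can change only along an edge labelled $S$, and only if the corresponding coset of type $S$ in $H$ is parallel to $R$. In that case Lemma \ref{lem:project} applies to the endpoint of the edge. This proves the claim. For $b=c'$ it contradicts the genericity of $y$.
\end{proof}

\begin{prop}\label{prop:bf}
Every chart can be extended so that its domain contains a given point of $\wh G$ and its image contains a given point of $H$.
\end{prop}

\begin{proof}
To enlarge the domain, attach generic points. For the image, it suffices to add a point $y\in f(c_0)H_S$ with $S$ irreducible, and we use induction on $|S|$. If $y$ is generic, attach it. Otherwise $y$ is reached from $f(C)$ by finitely many steps of smaller irreducible type, and the inductive hypothesis applies to each step in turn.
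\end{proof}

\subsection{The graph of parabolic subgroups}\label{subsec:parabolic}
A \emph{parabolic subgroup of type $S$} in $H$ is the stabilizer $U=xH_Sx^{-1}$ of a standard coset. It is equivalent to specify $S$ and the coset $P_U=xH_{S\cup S^\perp}$. Put $U^\perp=xH_{S^\perp}x^{-1}$. We call $U$ and $U'$ \emph{orthogonal} if $U'\subset U^\perp$. By Lemma \ref{lem:gates} (2), this means that $S'\subset S^\perp$ and that $P_U$ meets $P_{U'}$. In particular the relation is symmetric.

Let $\D(H)$ be the graph whose vertices are the parabolic subgroups of irreducible type, joined when orthogonal. We \emph{mark} the vertices whose type has at least two elements.

Two vertices of a graph are \emph{twins} if they have the same link. Given a graph $K$, possibly with marked vertices, form $\red K$ by collapsing each class of twins to a vertex. A class is marked in $\red K$ if it has more than one element or contains a marked vertex.

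\begin{prop}\label{prop:reduced}
The marked graphs $\red\D(H)$ and $\red\wh\Ga^e$ are partially isomorphic. Moreover, $\red\wh\Ga^e$ determines $\wh\Ga^e$ up to isomorphism.
\end{prop}

\begin{proof}
Define a marked graph $\wh\D$ like $\D(H)$, using the pairs $(S,x\wh G_{\wh{S\cup S^\perp}})$ with $x\in\wh G$. By Proposition \ref{prop:bf}, the set $H$ with the partitions into cosets of the $H_T$ is partially isomorphic to $\wh G$ with the partitions into cosets of the $\wh G_{\wh T}$. The graphs $\red\D(H)$ and $\red\wh\D$ are interpreted in these structures by the same formulas, so they are partially isomorphic.

The map $xt_Sx^{-1}\mapsto(S,x\wh G_{\wh{S\cup S^\perp}})$ is a surjection $\wh\Ga^e\to\wh\D$ which preserves adjacency. It also preserves non-adjacency, because $\wh G_{\wh S}$ commutes with $\wh G_{\wh T}$ when $T\subset S^\perp$. Its fibres are singletons if $|S|=1$ and are infinite otherwise. Thus $\red\wh\Ga^e\cong\red\wh\D$.

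Finally, if $u\neq u'$ are twins in an extension graph, so are all the $u^ku'u^{-k}$. Hence each class of twins is either a singleton or countably infinite.
\end{proof}

\section{Topological rigidity}\label{sec:rigid}

\subsection{Motivating discussion and overview}
This section proves the following.

\begin{thm}\label{thm:rigid}
If an asymptotic cone of $G(\Ga)$ is homeomorphic to an asymptotic cone of $G(\La)$, then $\wh\Ga^e\cong\wh\La^e$.
\end{thm}

Let $\Ga$ be the path with vertices $a,b,c,d$. The coset $M_{\{a,b,c\}}$ gives a subspace $\R\times T$ of $X$, where $T$ is an $\R$-tree. Lines in $T$ labelled $c$ are special, since further half-planes are attached along them. Lines labelled $a$ are not special, and cannot be told apart from lines spelled by powers of $ac$. So we cannot work with standard flats alone. On the other hand, a general line in $T$ may run through a complicated set of special segments, and we do not wish to keep track of this. We therefore first show that all maximal flats are preserved (Proposition \ref{prop:flats}). We then show that the flats along which nothing changes are preserved (Proposition \ref{prop:uniform}).

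\subsection{Supports of arcs}\label{subsec:supports}
An \emph{arc} is a non-degenerate geodesic segment in $X$. It is \emph{straight} if it is convex. A \emph{$k$-cube} is an isometric copy of an $\ell^1$-product of $k$ arcs. Its convex hull is the product of the hulls of its edges, so it is convex exactly when its edges are straight. A \emph{flat} is a convex isometric copy of $(\R^k,\ell^1)$, and a \emph{line} is a flat with $k=1$. Convex subsets of a flat are products of intervals.

Let $\gamma$ be an arc, and lift its endpoints to $\tilde x,\tilde y\in M$. A standard coset $R$ of $M$ \emph{carries} $\gamma$ if all but a negligible number of the hyperplanes separating $\tilde x$ from $\tilde y$ cross $R$. If $R$ and $R'$ carry $\gamma$, so does $\pi_R(R')$. Hence the minimal carriers are parallel to each other. Their stabilizer $U(\gamma)$ is the \emph{support} of $\gamma$, and their type is denoted by $S(\gamma)$. Parallel edges of a cube have the same support, and $U(\gamma')\subset U(\gamma)$ if $\gamma'\subset\gamma$.

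A parabolic subgroup $U$ \emph{passes through} $x\in X$ if $x$ has a lift in $P_U$. If finitely many pairwise orthogonal subgroups pass through $x$, then one lift serves for all of them, by Helly's property. In particular, the graph of irreducible parabolic subgroups through the base point is $\D(M_0)$.

\begin{lem}\label{lem:support}
\begin{enumerate}
\item $U(\gamma)$ passes through each $x\in\gamma$. If $\tilde x\in P_{U(\gamma)}$ is a lift of $x$, then $\gamma$ lies in the image of $\tilde xM_{S(\gamma)}$. If $\gamma$ is straight, then $S(\gamma)$ is irreducible.
\item Arcs issuing from one point span a cube if and only if their supports are pairwise orthogonal.
\item Let $U$ have irreducible type $S$ and pass through $x$. There is a line through $x$ all of whose subarcs have support $U$. If $|S|=1$, it is unique and contains every arc through $x$ with support $U$. If $|S|\ge2$, it can be chosen to meet finitely many given arcs issuing from $x$ only at $x$.
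\end{enumerate}
\end{lem}

We call a line as in (3) an \emph{axis} of $U$.

\begin{proof}
(1) Project a minimal carrier to the interval between lifts of the endpoints. The image is an interval $[a,b]$ whose endpoints are again lifts of the endpoints. By Lemma \ref{lem:gates} (1) and minimality, $a$ and $b$ lie in a coset parallel to the carrier. The image of this coset in $X$ is convex, so it contains $\gamma$. Parallel cosets whose images meet have the same image. If the type is a join, then the image is a product and a straight arc in it is parallel to one factor, contrary to minimality.

(2) If the supports are pairwise orthogonal, choose a common lift of the point and apply (1). Conversely, lift the corners of a square, and let $I,I'$ be the intervals in $M$ given by two opposite sides. Write $\pi_I(I')=[a,b]$, and let $T$ be the support of $a^{-1}b$. By Lemma \ref{lem:gates} (1), the corners have lifts $a,b,ak,bk$ with $k\in M_{T^\perp}$. So adjacent sides are carried by $aM_T$ and $aM_{T^\perp}$.

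(3) This follows from (1) and Lemma \ref{lem:paths}, with $F$ a set of lifts of the endpoints of the given arcs.
\end{proof}

A \emph{direction} at $x$ is a germ $p$ of a straight arc issuing from $x$. All short representatives have the same support $U(p)$, of type $S(p)$. Let $\Sigma_x$ be the flag complex whose vertices are the directions at $x$, joined when their supports are orthogonal. A \emph{cross-polytope} in $\Sigma_x$ is a join of pairs of distinct non-adjacent vertices.

Distinct non-adjacent directions, represented by $[x,a]$ and $[x,b]$, form a straight arc. Indeed $x\in[a,b]$, and a point of $[a,b]$ outside the two arcs would be a corner of a square spanned by initial subarcs of them. A standard coset which carries both arcs carries their union. So by Lemma \ref{lem:support} (1), the cubes of a cross-polytope together form a convex cube with $x$ in its interior.

A convex $k$-cube or a $k$-flat is \emph{maximal} if no $k$-cube inside it is a face of a $(k+1)$-cube of $X$. By Lemma \ref{lem:support}, a convex product $\prod\gamma_i$ is maximal if and only if
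\begin{equation}\label{eq:maximal}
\Big(\bigcup\nolimits_iS(\gamma_i')\Big)^\perp=\emptyset\quad\text{for all subarcs }\gamma_i'\subset\gamma_i .
\end{equation}
A simplex of $\Sigma_x$ is \emph{essential} if short representatives of its vertices span a maximal cube. Essential simplices are maximal simplices of $\Sigma_x$.

\subsection{Sheets}

\begin{definition}
A \emph{$k$-sheet} is a subset $N\subset X$ which is a topological $k$-manifold without boundary, such that $H_k(N,N\setminus y)\to H_k(X,X\setminus y)$ is non-zero for all $y\in N$.
\end{definition}

Homeomorphisms preserve sheets. We describe sheets by cubical approximation, in the manner of \cite{Bow18}.

\begin{lem}\label{lem:approx}
Take a finite set $\Pi\subset X$, a finite family of singular simplices closed under faces, and $\delta>0$. There is a cube complex $\Upsilon\subset X$ as in Section \ref{subsec:cones}, having $\Pi$ among its vertices, and a chain homotopy which moves the family into $\Upsilon$. The image and the track of a simplex $s$ lie in the convex hull of $s$ and within $\delta$ of $s$.
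\end{lem}

\begin{proof}
Subdivide until all simplices have hulls of diameter less than $\delta$. Choose $\Upsilon$ whose vertex set contains $\Pi$ and the vertices of the subdivision. For a small simplex $s$, both its hull and the intersection of its hull with $\Upsilon$ are contractible. Now apply the acyclic carrier theorem.
\end{proof}

\begin{lem}\label{lem:sheets}
\begin{enumerate}
\item The interior of a maximal cube is a sheet.
\item Near each point $x$, a $k$-sheet is a finite union of maximal $k$-cubes with corner $x$. The corresponding essential simplices form a non-zero reduced cycle in $\Sigma_x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose the class of a maximal $k$-cube $Q$ vanishes in $H_k(X,X\setminus y)$ for an interior point $y$. Apply Lemma \ref{lem:approx} to chains witnessing this, with $\Pi$ consisting of $y$ and the corners of $Q$. The complex $\Upsilon$ contains the edges of $Q$, as they are straight, and it is closed under medians. So $Q$ is a subcomplex of $\Upsilon$. The homotopy preserves $Q$ and its faces, hence the class of $Q$ vanishes in $H_k(\Upsilon,\Upsilon\setminus y)$. Therefore a $k$-cell in $Q$ is a face of a $(k+1)$-cell, which is a contradiction.

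(2) Let $z$ be the fundamental chain of a coordinate disc about $x$ in the sheet $N$. For $y\in X$ near $x$, the class of $z$ in $H_k(X,X\setminus y)$ is non-zero exactly when $y\in N$. Move $z$ into a complex $\Upsilon$ with vertex $x$, subdivided so that the star of $x$ is small. Relative to the complement of the open star, the result is homologous to a sum of $k$-cells $Q_1,\dots,Q_r$ with corner $x$. Thus $N\subset\bigcup Q_i$ near $x$. The intersection of $N$ with the interior of $Q_i$ is relatively closed, and it is relatively open by invariance of domain. It follows that near $x$ the manifold $N$ is the union of some of the $Q_i$.

Let $Q$ be one of these cubes. Its class in $H_k(X,X\setminus y)$ is non-zero at each interior point $y$. So no $k$-cube in $Q$ is a face of a $(k+1)$-cube. Suppose $Q=\gamma\times Q'$ with $\gamma$ not straight, and let $I$ be the hull of $\gamma$. A geodesic between the endpoints of $\gamma$ through a point of $I\setminus\gamma$ misses some $y_1\in\gamma$. Then $\gamma$ is trivial in $H_1(I,I\setminus y_1)$, and $Q$ is trivial in $I\times Q'$ at the interior points above $y_1$. This is impossible, so $Q$ is convex and maximal. Since $N$ is a manifold, each $(k-1)$-face at $x$ lies in exactly two of its cubes.
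\end{proof}

\subsection{Invariance of maximal flats}
The following is a form of the familiar lower bound for cycles in flag complexes; compare \cite{Mes}.

\begin{lem}\label{lem:count}
In a flag complex, let $z$ be a non-zero reduced cycle consisting of maximal simplices with $k$ vertices. Then $z$ has at least $2^k$ simplices, with equality only for a cross-polytope.
\end{lem}

\begin{proof}
The case $k=1$ is clear. In general, choose two simplices $\tau*p$ and $\tau*q$ of $z$. By maximality $p$ and $q$ are not adjacent. Their links $z_p,z_q$ in $z$ satisfy the hypothesis in $lk(p)$ and $lk(q)$, so each has at least $2^{k-1}$ simplices. In the case of equality $z=p*z_p+q*z_q$, and $\partial z=0$ gives $z_p=z_q$. Induction finishes the proof.
\end{proof}

\begin{lem}\label{lem:local}
Let $\iota:(\R^k,\ell^1)\to X$ map all sufficiently small boxes about each point isometrically onto convex sets. Then $\iota$ is an isometry onto a flat.
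\end{lem}

\begin{proof}
Fix $z\in X$. Using gates, we see that $u\mapsto d(z,\iota(u))$ has locally the form $c+\sum|u_i-c_i|$. So it is a sum of convex functions of one variable with slopes $\pm1$. As it is bounded below, it has this form globally. Taking $z$ in the image shows that $\iota$ is isometric. For general $z$, the point $\iota(c_1,\dots,c_k)$ is a gate. So the image is convex.
\end{proof}

For the rest of the section, $\varphi:X\to X'$ is a homeomorphism between cones of $G(\Ga)$ and $G(\La)$.

\begin{prop}\label{prop:flats}
The map $\varphi$ sends maximal flats to maximal flats.
\end{prop}

\begin{proof}
Fix $x\in X$ and $k$. By Lemma \ref{lem:sheets} we may regard germs of $k$-sheets at $x$ as finite sets of essential simplices. The \emph{cell} of an essential simplex $\sigma$ with $k$ vertices is the set of simplices which lie in every germ containing $\sigma$.

\emph{Step 1: we determine the cells.} For $q\in\sigma$ put
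\[
T_q=\Big(\bigcup\nolimits_{p\in\sigma\setminus q}S(p)\Big)^\perp,\qquad E=\{q\in\sigma:|T_q|=1\}.
\]
The set $T_q$ contains $S(q)$ and is disjoint from $S(q)^\perp$, so it is irreducible. It is the type of the parabolic subgroup $W_q=\bigcap_{p\in\sigma\setminus q}U(p)^\perp$, which passes through $x$.

For each $q\in\sigma$, choose a direction $q'\ne q$ along an axis of $U(q)$. By \eqref{eq:maximal}, all top simplices of the cross-polytope $N_\sigma$ with pairs $\{q,q'\}$ are essential. So $N_\sigma$ is the germ of a sheet.

If $q\in E$, the only directions adjacent to all of $\sigma\setminus q$ are $q$ and $q'$. So a cycle containing $\sigma$ also contains the simplex obtained by exchanging $q$ for $q'$. If $q\notin E$, we can replace $q'$ in $N_\sigma$ by a third direction along an axis of $W_q$. This gives the germ of a sheet which contains $\sigma$ and avoids $q'$. The simplices of $N_\sigma$ all have the same supports. Hence the cell of $\sigma$ consists of the $2^{|E|}$ simplices obtained by exchanges at vertices of $E$. We call $j=k-|E|$ the \emph{index} of the cell. Then $N_\sigma$ is the union of $2^j$ cells of index $j$.

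It follows that cells are the minimal non-empty sets of simplices common to finitely many germs $N_1,\dots,N_r$. The union of the common cubes is the closure of the interior of $\bigcap N_i$ in $N_1$. Thus $\varphi$ maps the cells at $x$ bijectively to the cells at $\varphi(x)$.

\emph{Step 2: the index is preserved.} Suppose $\varphi$ and $\varphi^{-1}$ preserve each index less than $j$, and let the cell of $\sigma$ have index $j$. Then $\varphi(N_\sigma)$ consists of $2^j$ cells of index at least $j$, each with at most $2^{k-j}$ simplices. By Lemma \ref{lem:count}, each has exactly $2^{k-j}$ simplices. The same argument applies to $\varphi^{-1}$.

\emph{Step 3: conclusion.} By Step 2, $\varphi$ preserves the number of simplices in a germ. A maximal $k$-flat $F$ is a sheet with $2^k$ simplices at each point. By Lemma \ref{lem:count}, $\varphi(F)$ is locally a convex cube. The coordinate changes are signed permutations followed by translations. Since $\varphi(F)$ is closed and simply connected, it is a complete Euclidean manifold isometric to $\R^k$. By Lemma \ref{lem:local} it is a flat, and it is maximal by Lemma \ref{lem:sheets} (2).
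\end{proof}

\subsection{Uniform flats}
A line is \emph{uniform} if $U(\gamma)^\perp$ is the same for all its subarcs $\gamma$. A flat is \emph{uniform} if its coordinate lines are. Axes are uniform.

\begin{prop}\label{prop:uniform}
A maximal flat $F$ is uniform if and only if it has the following property.
\begin{itemize}
\item[$(\dagger)$] Let $F_1$ be a maximal flat such that $F\cap F_1$ is a manifold without boundary near a point $y\in F\cap F_1$. Then some maximal flat $F_2$ agrees with $F_1$ near $y$ and meets $F$ in a manifold without boundary.
\end{itemize}
Hence $\varphi$ sends uniform maximal flats to uniform maximal flats.
\end{prop}

\begin{proof}
Suppose $F$ is uniform. Write $F=\prod\ell_i$ and $F_1=\prod\ell'_j$, with all lines passing through $y$. After reindexing, $F\cap F_1$ is the product of intervals $\ell_i\cap\ell'_i$, $i\le r$, each containing $y$ in its interior. Replace $\ell_i'$ by $\ell_i$ for $i\le r$. By uniformity, subarcs of different lines still have orthogonal supports, and \eqref{eq:maximal} still holds. So we get a maximal flat $F_2$, and $F\cap F_2=\prod_{i\le r}\ell_i$.

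Suppose the first factor of $F$ is not uniform. It contains arcs $\gamma_1\subset\gamma$ for which there is a vertex $s\in S(\gamma_1)^\perp\setminus S(\gamma)^\perp$. Shrink $\gamma_1$ until all its subarcs have the same support, and choose arcs $\gamma_i$ with this property in the other factors. Let $y$ be an interior point of $\prod\gamma_i$. Move all these arcs by parallelism so that they pass through $y$, and choose a lift $\tilde y\in P_{U(\gamma_1)}$.

Extend $T_1=S(\gamma_1)$, $T_2=\{s\}$ to a maximal clique $T_1,\dots,T_m$ of $\wh\Ga$. We choose an axis $\ell_j'$ of $\tilde yM_{T_j}\tilde y^{-1}$ through $y$ for each $j$. For $j=1$, prolong $\gamma_1$ at both ends by halves of axes; the result is a line by Lemma \ref{lem:local}. If $j>1$ and $|T_j|\ge2$, choose $\ell_j'$ to meet $F$ only at $y$. If $|T_j|=1$ and $\ell_j'$ shares an arc with $F$, then some $\gamma_i$ has the same support as $\ell'_j$ and so lies in it. Thus each $F\cap\ell_j'$ is either $\{y\}$ or a neighbourhood of $y$ in $\ell'_j$.

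The maximal flat $F_1=\prod\ell_j'$ therefore satisfies the hypothesis of $(\dagger)$. A flat $F_2$ as in $(\dagger)$ would contain the whole first coordinate line of $F$ through $y$, and an arc of $\ell_2'$ in another coordinate direction. This would give $s\in S(\gamma)^\perp$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By homogeneity, we may assume that $\varphi$ sends the base point $x$ to the base point. Let $\K$ be the graph of uniform lines through $x$, joined when they span a flat. Define $\K'$ for $X'$ in the same way. By uniformity, two lines are adjacent as soon as one pair of their subarcs have orthogonal supports. The maximal cliques of $\K$ correspond to the uniform maximal flats through $x$.

Assign to each line the support of one of its directions at $x$. This is a surjection $\K\to\D(M_0)$ which preserves adjacency and non-adjacency. A marked vertex has infinitely many axes. Suppose that $U$ is unmarked and has no twin other than itself, and that $\ell$ maps to $U$. The support of any subarc of $\ell$ containing $x$ is a twin of $U$, so $\ell$ is the unique axis of $U$. We conclude that $\red\K\cong\red\D(M_0)$. By Proposition \ref{prop:reduced}, it now suffices to prove $\K\cong\K'$.

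By Proposition \ref{prop:uniform}, $\varphi$ gives a bijection between the maximal cliques of $\K$ and $\K'$. Consider uniform maximal flats $F_1,\dots,F_r$ through $x$, and let $n$ be the number of lines through $x$ common to them. We claim that $n$ is the largest dimension of a manifold without boundary which lies in $B=\bigcap F_i$ and is itself a finite intersection of uniform maximal flats through $x$.

Such a manifold is a product of common lines, so its dimension is at most $n$. Conversely, let $\ell$ be a coordinate line of $F_1$ which meets $B$ in more than a point but does not lie in $B$. Then $\ell$ shares a direction with a different uniform line. By Lemma \ref{lem:support} (3), one of these two lines has a subarc through $x$ whose support $V$ is marked. An axis of $V$ is a twin of $\ell$, and can be chosen to meet $F_1$ only at $x$. Replacing each such $\ell$ by such an axis gives a uniform maximal flat which meets $B$ in $\R^n$. This proves the claim.

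So the bijection preserves the cardinalities of finite intersections of maximal cliques. We finish with a counting argument like that in \cite[Section 2.5]{H2}. Let $\mathfrak m$ be a set of maximal cliques. Since cliques are finite, inclusion--exclusion determines the number of vertices which lie in exactly the cliques of $\mathfrak m$. Thus the bijection of maximal cliques is induced by a bijection of vertices. Two distinct vertices are adjacent exactly when they share a maximal clique, so $\K\cong\K'$.
\end{proof}

\section{Reconstructing the metric}\label{sec:flex}

\subsection{Motivating discussion and overview}

\begin{thm}\label{thm:flex}
If $\wh\Ga^e\cong\wh\La^e$, then every asymptotic cone of $G(\Ga)$ is isometric to every asymptotic cone of $G(\La)$.
\end{thm}

Measure a standard line of $M$ with precision $\varepsilon\lambda$. It then looks like $\Z\times\Z$, where motion in the first coordinate is free and motion in the second has cost $\varepsilon$. The graph product of copies of $\Z\times\Z$ over $\Ga$ is $G(\Ga^e)\rtimes G(\Ga)$, and collapsing the free moves leaves $G(\Ga^e)$. This explains why the cone should depend only on an extension graph. However, distance can also be accumulated by infinitely many negligible syllables. The generators $t_S$ with $|S|\ge2$ account for this.

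Say that two pointed pseudo-metric spaces are \emph{$\delta$-close} if there is a correspondence between them which relates the base points and changes distances by at most $\delta$. Put $m=|\Ga|$.

\subsection{Walls}
Fix $\varepsilon>0$. For $s\in\Ga$, counting only the hyperplanes labelled $s$ gives a pseudo-metric on $M$ whose quotient is an $\R$-tree $T_s$. The projection $p_s:M\to T_s$ preserves medians, and $d_\lambda$ is the sum of these pseudo-metrics.

A \emph{cut} is a point $q$ in one of the trees $T_s$ whose distance from $p_s(1)$ is a positive multiple of $\varepsilon$. It partitions $M$ into two convex sets, namely
\[
\{x:q\in[p_s(1),p_s(x)]\}
\]
and its complement. Such a partition is a \emph{wall}. Its \emph{weight} is the number of cuts which define it, and is at most $m$. Let $\rho(x,y)$ be the total weight of the walls separating $x$ from $y$. Then
\begin{equation}\label{eq:rho}
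|\varepsilon\rho-d_\lambda|\le2m\varepsilon .
\end{equation}
If $x^{-1}y\in M_S$ and $k\in M_{S^\perp}$, then the same walls separate $x$ from $y$ and $xk$ from $yk$. This is seen in each tree separately.

\begin{lem}\label{lem:walls}
\begin{enumerate}
\item The minimal standard cosets crossed by a wall are parallel to each other. Their type is irreducible, and we call it the \emph{type} of the wall.
\item Any $x,y\in M$ are joined by a finite sequence in $[x,y]$ with the following property. Two consecutive points are either separated by no wall, or are separated by exactly one wall and lie in a minimal coset for it.
\item Let $R$ be a minimal coset for a wall $W$. Let $x,y$ and $x',y'$ be pairs in $R$, each separated by $W$ alone, with $y,y'$ on the same side. Then $\rho(y,y')=0$.
\item Let $S$ be irreducible with $|S|\ge2$, let $F\subset M$ be finite and let $x\in F$. Some $y\in xM_S$ is separated from $x$ by exactly one wall, which has type $S$ and does not separate points of $F$.
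\end{enumerate}
\end{lem}

\begin{proof}
If a wall crosses a gated set $C$, then every point lies on the same side as its gate in $C$, because both sides are convex.

(1) A wall which crosses $R$ and $R'$ therefore crosses $\pi_R(R')$. This gives the parallelism. A wall which crosses a product crosses a coset of one of the factors, so a minimal coset has irreducible type.

(2) Two distinct walls separating $x$ from $y$ induce distinct partitions of $[x,y]$. So some point of $[x,y]$ is separated from $x$ by just one of the two. By induction on the number of walls, we may assume that a single wall $W$ separates $x$ from $y$. Project to $[x,y]$ two points of a minimal coset which are separated by $W$. The images are separated by $W$ and lie in a coset of the same type. Insert them between $x$ and $y$.

(3) Let $a,b$ be the gates of $x',y'$ in $[x,y]$. They are separated by $W$, so by minimality the support of $a^{-1}b$ is the type $S$ of $R$. The gate of $b$ in $[x',y']$ is $bk$ with $k\in M_{S^\perp}$. Both $b$ and $bk$ lie in $R$, so $k=1$. Thus $b$ lies in both intervals, and $\rho(y,b)=\rho(b,y')=0$.

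(4) Apply Lemma \ref{lem:paths} (3) to $F\cup\{1\}$. For $s\in S$, the positive half of the resulting $S$-path projects to a ray in $T_s$. This ray meets the subtree spanned by $p_s(F\cup\{1\})$ only at $p_s(x)$. So some walls cross the half-path, and none of them separates points of $F$. Let $W$ be such a wall, and project a minimal coset for $W$ to the interval between two points of the half-path separated by $W$. The image is crossed by $W$, so it has positive $d_\lambda$-diameter. By Lemma \ref{lem:paths} (2), the type of $W$ is $S$. Now (2) provides $y$.
\end{proof}

\subsection{Weighted charts}
Let $\Delta$ be a finite graph. An \emph{$m$-height system} on $G(\Delta)$ is a family of functions $\eta_w:G(\Delta)\to\Z$, indexed by $w\in\Delta^e$, such that:
\begin{itemize}
\item $\eta_w$ is a function of $h_w$, and $\eta_w(1)=0$;
\item each value of $\eta_w$ is taken at infinitely many values of $h_w$;
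\item the values of $\eta_w$ are unbounded above and below, and consecutive values differ by at most $m$.
\end{itemize}
It defines the pseudo-metric $d_\eta(x,y)=\sum_w|\eta_w(x)-\eta_w(y)|$. We regard a pointed integer-valued pseudo-metric space as a first-order structure, with one relation for each distance.

\begin{prop}\label{prop:model}
There is an $m$-height system $\eta$ on $\wh G$ such that $(\wh G,d_\eta,1)$ embeds elementarily in $(M,\rho,1)$.
\end{prop}

\begin{proof}
A \emph{weighted chart} is a chart $f:C\to M$, together with functions $\eta_w:C\to\Z$ of $h_w$ for $w\in\wh\Ga^e$, satisfying two conditions.
\begin{enumerate}
\item[(a)] $\rho(f(c),f(c'))=\sum_w|\eta_w(c)-\eta_w(c')|$.
\item[(b)] Suppose $c,c'$ lie on a line of $w$, and $w$ has label $S$. Then all walls separating $f(c)$ from $f(c')$ have type $S$. There is exactly one if $\eta_w(c)$ and $\eta_w(c')$ are consecutive values of $\eta_w$.
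\end{enumerate}
A wall is \emph{old} if it separates points of $f(C)$, and \emph{new} otherwise. Take $c_0\in C$ and an irreducible $S$. Put $R=f(c_0)M_S$ and $w=c_0t_Sc_0^{-1}$. We call $c_0$ \emph{extreme} if $\eta_w(c_0)$ is the largest or the smallest value of $\eta_w$. There are two situations in which we attach a point $y\in R$ at $c_0$.
\begin{enumerate}
\item[(A)] The point $y$ is generic and $\rho(f(c_0),y)=0$. We give the added points the value $\eta_w(c_0)$.
\item[(B)] The point $c_0$ is extreme, and $y$ is separated from $f(c_0)$ by exactly one wall, which is new and has type $S$. Then $y$ is generic, since no step of smaller type crosses this wall. We give the added points a value beyond the extreme one, differing from it by the weight of the wall.
\end{enumerate}
The other functions $\eta_{w'}$ need no extension. Parallel steps cross the same walls, so (a) and (b) persist in both cases.

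\emph{Step 1: old walls.} Suppose $y\in R$ is separated from $f(c_0)$ by exactly one wall $W$, which is old and has type $S$. We show that $\rho(y,f(c))=0$ for some $c\in C$ with $f(c)\in R$. Since $C$ is connected, (a) and (b) give two points on a line labelled $S$ whose images are separated by $W$ alone. These images lie in a minimal coset for $W$, which is parallel to $R$. By Lemma \ref{lem:project} their gates in $R$ belong to $f(C)$. Now apply Lemma \ref{lem:walls} (3).

If $|S|=1$, then $R$ projects onto a line in a single tree, and exactly two walls crossing $R$ are adjacent to $f(c_0)$. By what we have just shown, together with (a) and (b), at least one of them is new if and only if $c_0$ is extreme. Combining this with Lemma \ref{lem:walls} (4), we see that for every $S$ an attachment (B) is possible at every extreme point.

\emph{Step 2: any point of $M$ can be added to the image.} We add $y\in R$ by induction on $|S|$. By Lemma \ref{lem:walls} (2) and the inductive hypothesis, we may assume that $y$ is separated from $f(c_0)$ by no wall, or by exactly one wall $W$, of type $S$. If $y$ is not generic, the inductive hypothesis applies as in Proposition \ref{prop:bf}. So let $y$ be generic.

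If there is no wall, use (A). If $W$ is old, use (A) at the point given by Step 1. If $W$ is new and $|S|=1$, then $c_0$ is extreme and we use (B). Finally let $W$ be new and $|S|\ge2$. Choose $s\in S$ and first make an attachment (A) of type $\{s\}$ at $c_0$. Let $c_1$ be the added point on the $s$-line through $c_0$. As $s$ and $t_S$ do not commute, the line $c_1\langle t_S\rangle$ meets the enlarged domain only in $c_1$. So $c_1$ is extreme. The wall $W$ is still new, and we use (B) at $c_1$.

\emph{Step 3: conclusion.} Start with $C=\{1\}$ and $f(1)=1$, and form an increasing sequence of weighted charts. Using (A), we arrange that the domains exhaust $\wh G$ and that each value of each $\eta_w$ is repeated infinitely often. Using (B), we make each $\eta_w$ unbounded in both directions. Using Step 2, we arrange that the image is closed under Skolem functions for $(M,\rho,1)$. These are countably many tasks. The union of the sequence is the required embedding.
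\end{proof}

\subsection{Height systems}

\begin{prop}\label{prop:heights}
If $\eta$ is an $m$-height system on $G(\Delta)$, then $(G(\Delta),d_\eta)$ is $2m|\Delta|$-close to $G(\Delta^e)$ with its word metric multiplied by $m$.
\end{prop}

\begin{proof}
Write $x\in G(\Delta)$ as a reduced product of syllables $s_1^{k_1}\cdots s_r^{k_r}$. The $i$-th syllable runs along a line of some $w_i\in\Delta^e$. We have $h_{w_i}(x)=k_i$, and all other heights of $x$ vanish.

\emph{Step 1: rounding.} For $s\in\Delta$, let $\delta_s(x)$ be the sum of $|\eta_w(x)|$ over all $w$ labelled $s$. For such a $w$, let $\delta_w$ be the value of $\delta_s$ at the gate of $1$ in $P_w$. This is the contribution of the earlier $s$-syllables in any reduced word with a syllable along $w$. Put
\[
\eta'_w=\operatorname{sign}(\eta_w)\Big(\Big\lfloor\frac{\delta_w+|\eta_w|}{m}\Big\rfloor-\Big\lfloor\frac{\delta_w}{m}\Big\rfloor\Big).
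\]
Then $\eta'$ is a $1$-height system.

Given $x$ and $y$, their sequences of $s$-syllables agree up to some point. The next syllables may share a vertex $w$, and after that the sequences have no vertex in common. So the label $s$ contributes $\delta_s(x)+\delta_s(y)-2\delta$ to $d_\eta(x,y)$, where $\delta$ is the $\eta$-length of the common part. The sums for $\eta'$ telescope, and the contribution to $d_{\eta'}(x,y)$ is
\[
\lfloor\delta_s(x)/m\rfloor+\lfloor\delta_s(y)/m\rfloor-2\lfloor\delta/m\rfloor .
\]
Hence $|d_\eta-md_{\eta'}|\le2m|\Delta|$.

\emph{Step 2: the metric quotient of $d_{\eta'}$ is $G(\Delta^e)$.} We relabel syllables, as in the uniqueness theorem for right-angled buildings \cite{HP}. Let $\widetilde G$ be the graph product of copies of $\Z^2$ over $\Delta$. For each $w$, choose a bijection $\theta_w:\Z\to\Z^2$ with $\theta_w(0)=0$, such that the second coordinate of $\theta_w\circ h_w$ is $\eta'_w$. Define
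\[
\Theta(x)=\theta_{w_1}(k_1)\cdots\theta_{w_r}(k_r),
\]
where the $i$-th factor lies in the vertex group of $s_i$. Exchanging commuting syllables does not change their vertices $w_i$, so $\Theta$ is well defined. It is bijective by induction on the number of syllables.

The same syllables cancel and merge in $x^{-1}y$ and in $\Theta(x)^{-1}\Theta(y)$. So the latter has as syllables the non-zero elements among the $\theta_w(h_w(y))-\theta_w(h_w(x))$. Thus $\Theta$ takes $d_{\eta'}$ to the word pseudo-metric on $\widetilde G$ in which the first generator of each $\Z^2$ has length $0$ and the second has length $1$.

Comparing presentations gives $\widetilde G=G(\Delta^e)\rtimes G(\Delta)$. Here $G(\Delta)$ is generated by the first generators, and the vertices of $\Delta^e$ are the $G(\Delta)$-conjugates of the second generators. The metric quotient is therefore $G(\Delta^e)$ with its word metric.
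\end{proof}

\subsection{From approximations to isometries}
We view a pointed metric space as a structure of continuous logic \cite{BBHU,FHS}, in which quantifiers range over closed balls about the base point. Then $X$ is the ultraproduct of the spaces $(G,d/\lambda_n)$. We need the following result about the right-angled building with countably infinite panels.

\begin{thm}[\cite{BMZ}]\label{thm:bmz}
Let $\Delta$ be a finite graph. The set $G(\Delta)$, with the equivalence relations whose classes are the standard cosets of each type, has an $\omega$-stable theory.
\end{thm}

The graph $\Delta^e$ is interpretable in this structure, so it is stable.

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Let $Y_\varepsilon$ be $G(\wh\Ga^e)$ with its word metric multiplied by $\varepsilon$. By \eqref{eq:rho} and Propositions \ref{prop:model} and \ref{prop:heights}, we can pass from $X$ to $Y_{m\varepsilon}$ in three moves. The first and the last replace a space by an $O(\varepsilon)$-close one, and the middle one is an elementary equivalence.

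All the spaces involved are $O(\varepsilon)$-close to geodesic spaces. So a point at distance $R+O(\varepsilon)$ from the base point lies within $O(\varepsilon)$ of the ball of radius $R$. By induction on formulas, the first and last moves change the values of a fixed formula by an amount which tends to $0$ with $\varepsilon$, uniformly in the arguments. Hence, for each sentence $\psi$,
\[
\psi^X=\lim_{\varepsilon\to0}\psi^{Y_\varepsilon}.
\]
So the theory of $X$ depends only on $\wh\Ga^e$.

This theory is stable. Otherwise there are a formula $\psi$, numbers $r<r'$, and arbitrarily long sequences of tuples $a_i,b_i$ in $X$ with $\psi(a_i,b_j)\le r$ for $i<j$ and $\psi(a_i,b_j)\ge r'$ for $i>j$. After a small change of $r$ and $r'$, the same holds in $Y_\varepsilon$ for one fixed small $\varepsilon$. But each ball of $Y_\varepsilon$ is interpretable in the graph $\wh\Ga^e$. Indeed, its points are words of bounded length, and distances are determined by the signs of the letters and by the equalities and adjacencies between them. So $\wh\Ga^e$ would have the order property, contrary to Theorem \ref{thm:bmz}.

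Next we show that $X$ is $2^{\aleph_0}$-saturated. This is proved in \cite{FHS} for ultrapowers of a stable structure, and we recall the argument since it applies equally to ultraproducts. Let $p$ be a type over an elementary submodel $N$ of density less than $2^{\aleph_0}$. Choose a separable $N_0\prec N$ over which $p$ does not fork. As $X$ is $\aleph_1$-saturated, it contains a Morley sequence $a_1,a_2,\dots$ in $p|N_0$. This is an indiscernible set over $N_0$, and its type is given by countably many conditions.

Choose representatives $(a_i(n))_n$, and representatives for the parameters of the conditions. There are integers $k_n$ with $\lim_\omega k_n=\infty$ such that, for $\omega$-almost all $n$, all tuples with distinct indices from $a_1(n),\dots,a_{k_n}(n)$ satisfy the first $k_n$ conditions to within $1/k_n$. So the elements $(a_{i_n}(n))_n$ with $i_n\le k_n$ form a Morley sequence indexed by a set of size $2^{\aleph_0}$. By stability, one of them is independent from $N$ over $N_0$. It realizes $p$.

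Thus any cones of $G(\Ga)$ and $G(\La)$ are elementarily equivalent, $2^{\aleph_0}$-saturated and of cardinality $2^{\aleph_0}$. They are therefore isomorphic, that is, isometric.
\end{proof}

\section{The isomorphism problem for extension graphs}\label{sec:algorithm}

\subsection{Motivating discussion and overview}

\begin{thm}\label{thm:algorithm}
It is decidable whether two finite graphs $\Delta,\Delta'$ have isomorphic extension graphs.
\end{thm}

A \emph{double} of a finite graph is obtained by gluing a second copy to it along the closed star of a vertex. The graph $K=\Delta^e$ is an increasing union of iterated doubles of $\Delta$ \cite{KK}. An isomorphism from $K$ to $K'=(\Delta')^e$ thus produces an infinite chain in which iterated doubles of $\Delta$ and of $\Delta'$ alternate. We bound the sizes of the graphs in this chain, and we show that a computable number of its terms suffices to force an isomorphism.

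A \emph{$0$-map} between two graphs is an isomorphism between finite full subgraphs, possibly empty. It is an \emph{$(n+1)$-map} if it extends to an $n$-map with any given finite set in its domain, and also to an $n$-map with any given finite set in its image. The class of $n$-maps is closed under restriction, inversion and composition. A $1$-map preserves the existence and the non-existence of paths with prescribed adjacencies to its domain.

\subsection{Doubles and branches}
For $L\subset K$, two sets are \emph{free over $L$} if no component of $K\setminus L$ meets both. We say \emph{$v$-free} when $L=St(v)$. If $A_0,A_1$ are finite, then $A_0$ and $v^kA_1$ are $v$-free for all large $k$.

\begin{lem}\label{lem:paste}
Let $\gamma$ be an automorphism of $K$ fixing $L$ pointwise, and let $A_0,A_1$ be finite. Suppose $A_0$ is free over $L$ from both $A_1$ and $\gamma A_1$. Then some automorphism fixes $L\cup A_0$ pointwise and agrees with $\gamma$ on $A_1$.
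\end{lem}

\begin{proof}
Fix the components meeting $A_0$ and apply $\gamma$ to those meeting $A_1$. This finite partial injection extends to a permutation of the components of $K\setminus L$ which preserves each $\langle\gamma\rangle$-orbit. Realize it on each component by a power of $\gamma$.
\end{proof}

A subgraph $C\subset K$ is \emph{convex} if $C=\{v:P_v\cap Y\ne\emptyset\}$ for a finite non-empty convex set $Y\subset G(\Delta)$. Taking $Y=\{1\}$ gives $\Delta$. For $v\in C$, let $k$ be the number of values of $h_v$ on $Y$, and let $\gamma=v^{\pm k}$. Then $Y\cup\gamma Y$ is convex, and $C$ and $\gamma C$ are $v$-free. So $C\cup\gamma C$ is convex and is a double of $C$. Inside $K$, doubles will always be of this form. Any edge leaving $Y$ is absorbed by one doubling, so the iterated doubles of $C$ exhaust $K$. In the same way, doubling only along vertices of $lk(v)$ exhausts $St(v)$.

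\begin{lem}\label{lem:neighbour}
Let $C$ be convex, let $v,w\in C$ be adjacent, and let $Z$ be a $w$-branch meeting $C$. If $Z$ contains a neighbour of $v$, then so does $Z\cap C$.
\end{lem}

\begin{proof}
Take a path from $Z\cap C$ to $v$ which avoids $St(w)$ except at its end. It lies in an iterated double of $C$, so it suffices to push such a path from a double $C\cup\gamma C$, along a vertex $u$, back into $C$. If $u\in St(w)$, then $\gamma$ fixes $w$, and we apply $\gamma^{-1}$ to the vertices outside $C$. Otherwise we replace each of these vertices by $u$.
\end{proof}

\subsection{Shortening}
A finite set $A\subset K$ is \emph{taut} if the following holds for each vertex $v\notin A$. Whenever $a,b\in A$ lie in different $v$-branches, there is $w\in A\setminus St(v)$ such that $a,b$ lie in different components of $K\setminus(lk(v)\cap lk(w))$. The image of a taut set under a $2$-map is taut, as one sees by pulling back $v$.

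\begin{lem}\label{lem:taut}
Convex subgraphs are taut.
\end{lem}

\begin{proof}
Let $C$ come from $Y$, and let $v\notin C$. The first edge of a shortest path from $Y$ to $P_v$ lies on a line of some $w\in C$, and its hyperplane separates $Y$ from $P_v$. So $v$ lies in a $w$-branch $Z$ disjoint from $C$, and $St(v)\setminus St(w)\subset Z$. Given a path between vertices of $C$ which avoids $lk(v)\cap lk(w)$, apply $w$ to those of its vertices which lie in $Z$. The new path has the same ends and avoids $St(v)$.
\end{proof}

For $a\in K$, put $|a|=d(1,P_a)$. The \emph{ball} $\{a:|a|\le r\}$ is finite and computable. The next lemma is related to the shuffling of branches in \cite[Section 6]{H2}.

\begin{lem}\label{lem:shorten}
There is a computable function $B$ with the following property. If $A\subset K$ is taut and $r\in\N$, then some automorphism of $K$ fixes each $a\in A$ with $|a|\le r$ and carries $A$ into the ball of radius $B(|\Delta|,|A|,r)$.
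\end{lem}

\begin{proof}
Suppose $|b_0|$ is very large for some $b_0\in A$. We find an automorphism which fixes the required vertices and decreases $\sum_{a\in A}|a|$. Repeating this proves the lemma. Let $q$ exceed $r$, $4|\Delta|+2$, and the Ramsey number for triangles with $|A|^2$ colours.

\emph{Step 1: choice of a segment.} Take a shortest path from $1$ to $P_{b_0}$. Each of its hyperplanes partitions $A$ into sets $A_-,A_0,A_+$, according as $P_a$ lies on the side of $1$, is crossed, or lies on the other side. Along a nested sequence of hyperplanes, $A_-$ increases and $A_+$ decreases. So for each label the partition changes at most $2|A|$ times. If $|b_0|$ exceeds a computable bound, there is a subpath of length $q^{|\Delta|}$ on which the partition depends only on the label.

This subpath contains $q$ consecutive blocks of equal support. To see this, cut it into $q$ equal pieces, and repeat inside any piece of smaller support. Let $S$ be an irreducible join factor of this support, and delete the letters outside $S$. We obtain a geodesic through points $x_0,\dots,x_q$ in a standard coset $R$ of type $S$, with all blocks of support $S$. Its hyperplanes are among those of the subpath. By Lemma \ref{lem:blocks} (1), for any $s,s'\in S$ a hyperplane labelled $s'$ is nested between two labelled $s$. So all these hyperplanes give the same partition, and $b_0\in A_+$. Each $a\in A_+$ has $|a|\ge q>r$.

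\emph{Step 2: separation.} Let $L=\{u\in K:\pi_R(P_u)=R\}$. Then $\Stab(R)$ fixes $L$ pointwise, and $A\cap L=A_0$ by Lemma \ref{lem:blocks} (2). We claim that $A_-$ and $A_+$ are free over $L$. Let $v$ be the vertex to which some hyperplane of a middle block belongs. Any $a\in A_-$ and $b\in A_+$ have different $v$-heights, so they lie in different $v$-branches. If $|S|=1$, then $L=St(v)$ and the claim follows.

If $|S|\ge2$, then $v\notin L$. By Lemma \ref{lem:blocks} (2), no hyperplane of the first or last block crosses $P_v$. In particular $v\notin A$, and tautness gives $w\in A\setminus St(v)$ such that $lk(v)\cap lk(w)$ separates $a$ from $b$. As $w\notin St(v)$, it lies in $A_-$ or $A_+$. Hence $P_w$ is separated from $P_v$ by all hyperplanes of the first block or by all hyperplanes of the last. For $u\in lk(v)\cap lk(w)$, the set $P_u$ meets both $P_v$ and $P_w$, so $u\in L$. This proves the claim.

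\emph{Step 3: the move.} For $i<j$ put $g_{ij}=x_ix_j^{-1}\in\Stab(R)$. Let $b\in A_+$, and let $z$ be the gate of $1$ in $P_b$. By Lemma \ref{lem:gates} (1), a geodesic from $1$ to $z$ passes through $x_ik$ and then $x_jk$, for some $k$ supported in $S^\perp$. Since $g_{ij}x_jk=x_ik$, we get $|g_{ij}b|<|b|$.

For some $i<j$, the sets $A_-$ and $g_{ij}A_+$ are free over $L$. Otherwise Ramsey's theorem gives three indices $i<j<l$ and components $Z_\pm$ of $K\setminus L$ meeting $A_\pm$, such that $g_{ij}$, $g_{jl}$ and $g_{il}=g_{ij}g_{jl}$ all map $Z_+$ to $Z_-$. Then $g_{ij}Z_-=Z_-=g_{ij}Z_+$, so $Z_-=Z_+$, contrary to Step 2. Lemma \ref{lem:paste} now gives an automorphism which fixes $A_-\cup A_0$ and agrees with $g_{ij}$ on $A_+$.
\end{proof}

\subsection{Gluing partial isomorphisms}
In this subsection all maps go from $K$ to $K$. The point of the next three lemmas is that the level $n$ does not drop.

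\begin{lem}\label{lem:double}
Let $\beta$ be an $n$-map with domain $A$, and let $v\in A$. Let $\gamma,\gamma'$ be automorphisms fixing pointwise $St(v)$ and $St(\beta v)$ respectively. Suppose that $A,\gamma A$ are $v$-free and that $\beta A,\gamma'\beta A$ are $\beta v$-free. Then $\beta\cup\gamma'\beta\gamma^{-1}$ is an $n$-map.
\end{lem}

\begin{proof}
The case $n=0$ is clear. For $n>0$, by symmetry it is enough to add a finite set $F$ to the domain. Let $F_1$ be the part of $F$ in the branches meeting $\gamma A$, and let $F_0=F\setminus F_1$. Extend $\beta$ to an $(n-1)$-map $\beta'$ on $A\cup F_0\cup\gamma^{-1}F_1$. Put $v'=\beta v$. By induction, $\beta'\cup v'^k\beta'v^{-k}$ is an $(n-1)$-map for large $k$.

We use Lemma \ref{lem:paste} twice. Precompose with an automorphism which fixes $A\cup F_0$ and agrees with $v^k\gamma^{-1}$ on $\gamma A\cup F_1$. Postcompose with one which fixes $\beta A$ and agrees with $\gamma'v'^{-k}$ on $v'^k\beta A$. The result is the required extension.
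\end{proof}

We say that $\beta$ is an \emph{$n$-map over $v$} if $\beta\cup\id_E$ is an $n$-map for every finite $E\subset St(v)$.

\begin{lem}\label{lem:star}
Let $n\ge1$, let $C$ be convex, and let $v\in C$. Suppose that $\beta$ is an $n$-map whose domain $A$ satisfies $C\cap St(v)\subset A\subset C$, and that $\beta$ is the identity on $C\cap St(v)$. Then $\beta$ is an $n$-map over $v$.
\end{lem}

\begin{proof}
Put $E=C\cap St(v)$, and let $C\cup\gamma C$ be a double along some $w\in C\cap lk(v)$. Since such doubles exhaust $St(v)$, it suffices to prove that $\beta\cup\id_{\gamma E}$ is an $n$-map.

Call a $w$-branch \emph{near} if it contains a neighbour of $v$. This property is invariant under $w$. Suppose $\beta a$ lies in a near branch. As $\beta$ is a $1$-map, so does $a$. By Lemma \ref{lem:neighbour}, the branch of $a$ contains a vertex of $E$, and then $\beta a$ lies in the same branch. So every near branch meeting $\beta A$ meets $C$.

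Let $\gamma'$ fix $St(w)$, agree with $\gamma$ on the near branches, and agree with a high power of $w$ on the others. Then $\beta A$ and $\gamma'\beta A$ are $w$-free, and $\gamma'=\gamma$ on $E$. Apply Lemma \ref{lem:double} and restrict to $A\cup\gamma E$.
\end{proof}

\begin{lem}\label{lem:glue}
Let $\beta_0,\beta_1$ be $n$-maps over $v$. If their domains $A_0,A_1$ are $v$-free and their images are $v$-free, then $\beta_0\cup\beta_1$ is an $n$-map.
\end{lem}

\begin{proof}
Again the case $n=0$ is clear, and for $n>0$ it is enough to add a finite set $F$ to the domain. Split $F=F_0\cup F_1$ so that $A_0\cup F_0$ and $A_1\cup F_1$ are $v$-free. Choose a convex $C$ containing these sets and $v$, and put $E=C\cap St(v)$. Extend $\beta_i\cup\id_E$ to an $(n-1)$-map $\beta_i'$ on $A_i\cup F_i\cup E$. For large $k$, the images of $\beta_0'$ and $v^k\beta_1'$ are $v$-free. Their union is an $(n-1)$-map. This is clear for $n=1$, and for $n>1$ it follows from Lemma \ref{lem:star} and induction. Finally, postcompose with an automorphism which fixes $\beta_0A_0$ and agrees with $v^{-k}$ on $v^k\beta_1A_1$.
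\end{proof}

\begin{lem}\label{lem:propagate}
Let $n\ge1$. If every $n$-map with domain $\Delta$ is an $(n+1)$-map, then the same is true for every iterated double of $\Delta$.
\end{lem}

\begin{proof}
Assume the statement for $C_0$, and let $C=C_0\cup C_1$ be a double of $C_0$ along $v$. The statement also holds for the translate $C_1$. Let $\beta$ be an $n$-map with domain $C$. By Lemma \ref{lem:double}, it extends to an $n$-map on any iterated double of $C$. So we need only add a finite set $F$ to the image.

Since $\beta|_{C_0}$ is an $(n+1)$-map, there is an $n$-map $\alpha$ on $\beta C\cup F$ such that $\alpha\beta$ is the identity on $C_0$. The restriction of $\alpha\beta$ to $C_1$ is an $n$-map, and hence an $(n+1)$-map. It fixes $C_1\cap St(v)$, so by Lemma \ref{lem:star} it is an $(n+1)$-map over $v$. Its image is $v$-free from $C_0$, because $\alpha\beta$ is a $1$-map. By Lemma \ref{lem:glue}, $\alpha\beta$ is an $(n+1)$-map on $C$. Extend it to an $n$-map with image $\alpha(\beta C\cup F)$ and compose with $\alpha^{-1}$.
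\end{proof}

\begin{prop}\label{prop:rank}
One can compute from $\Delta$ a number $N$ with the following property. If $K'$ is a countable graph and the empty map from $K$ to $K'$ is an $N$-map, then $K\cong K'$.
\end{prop}

\begin{proof}
Let $O_n$ be the set of $n$-maps from $K$ to $K$ with domain $\Delta$. These sets are non-empty, decreasing, and invariant under automorphisms. By Lemmas \ref{lem:taut} and \ref{lem:shorten}, the number of orbits in $O_2$ has a computable upper bound $N_0$. So $O_n=O_{n+1}=O_{n+2}$ for some $2\le n\le2N_0$.

By Lemma \ref{lem:propagate}, every $n$-map on an iterated double of $\Delta$ is an $(n+2)$-map. We can therefore add any finite set to its image, and then enlarge the domain to an iterated double again, while keeping an $n$-map. So these maps form a back-and-forth system and extend to automorphisms. Consequently every $(n+1)$-map from $K$ to $K$ extends to an automorphism.

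Take $N=2N_0+3$. Let $\beta$ be an $(n+1)$-map from $K$ to $K'$, and let $F\subset K'$ be finite. There is an $(n+2)$-map $\alpha$ from $K'$ to $K$ which is defined on $F$ and on the image of $\beta$. Then $\alpha\beta$ extends to an automorphism $\gamma$. So $\alpha^{-1}\gamma$ is an $(n+2)$-map which extends $\beta$ and has $F$ in its image. In particular $\beta$ is an $(n+2)$-map, so its domain can be enlarged as well. Thus the $(n+1)$-maps from $K$ to $K'$ form a back-and-forth system.
\end{proof}

\subsection{The algorithm}
An inclusion of a full subgraph $\Theta\subset\Theta'$ gives an inclusion of a full subgraph $\Theta^e\subset(\Theta')^e$. We say that an inclusion has \emph{level $n$} if all its finite restrictions are $n$-maps.

\begin{lem}\label{lem:level}
If $\Theta'$ is an iterated double of $\Theta$, then $(\Theta')^e\cong\Theta^e$, and the inclusion $\Theta^e\subset(\Theta')^e$ has level $n$ for all $n$.
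\end{lem}

\begin{proof}
It is enough to treat one double, along $v$. Send $v$ to $v^2$, and send the two copies of any other vertex $u$ to $u$ and $vuv^{-1}$. This identifies $G(\Theta')$ with a subgroup of index two in $G(\Theta)$, and induces an isomorphism of extension graphs; see \cite[Section 2.4]{H2}. Under this isomorphism the inclusion becomes the map $\iota:\Theta^e\to\Theta^e$ induced by $v\mapsto v^2$.

The map $\iota$ is the identity on $\Theta$. Suppose its restriction to a convex $C$ is an $n$-map, and let $C\cup\gamma C$ be a double along $w$. The substitution $v\mapsto v^2$ preserves reduced words, so it multiplies $w$-heights by $1$ or $2$. Hence $\iota C$ and $\iota\gamma C$ are $\iota w$-free, and $\iota\gamma=\gamma'\iota$ for a power $\gamma'$ of $\iota w$. By Lemma \ref{lem:double}, the restriction of $\iota$ to $C\cup\gamma C$ is an $n$-map. Induction completes the proof.
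\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algorithm}]
Let $N$ be as in Proposition \ref{prop:rank}. A \emph{ladder} is a chain of finite graphs
\[
\Delta=\Theta_0\subset\Theta_1\subset\dots\subset\Theta_{N+1},
\]
each full in the next, in which $\Theta_1$ is isomorphic to an iterated double of $\Delta'$ and each $\Theta_{i+2}$ is an iterated double of its subgraph $\Theta_i$.

Suppose a ladder exists, and put $K_i=\Theta_i^e$. We show by induction on $n$ that $K_i\subset K_{i+1}$ has level $n$ whenever $i+n\le N$. The case $n=0$ is clear. Let $n>0$ and let $A\subset K_i$ be finite. The inductive hypothesis lets us enlarge the domain of $\id_A$. Now let $F\subset K_{i+1}$ be finite. The inclusion of $A\cup F$ in $K_{i+2}$ is an $(n-1)$-map from $K_{i+1}$ to $K_{i+2}$. By Lemma \ref{lem:level}, $\id_A$ extends to an $(n-1)$-map on $A\cup F$ from $K_{i+2}$ to $K_i$. The inverse of the composition adds $F$ to the image of $\id_A$, as required. For $i=0$ and $n=N$, Proposition \ref{prop:rank} gives $K\cong K_1\cong K'$.

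Conversely, let $\alpha:K\to K'$ be an isomorphism. We build a ladder of computably bounded size. The set $\alpha\Theta_0$ is taut. By Lemma \ref{lem:shorten}, after changing $\alpha$ by an automorphism, it lies in a computable ball. So it lies in a computable iterated double $\Theta_1\subset K'$ of $\Delta'$. Next, $\alpha^{-1}\Theta_1$ is taut and contains $\Theta_0$. After changing $\alpha$ by an automorphism of $K$ which fixes $\Theta_0$ pointwise, $\alpha^{-1}\Theta_1$ lies in a computable iterated double $\Theta_2$ of $\Theta_0$. We continue in this way, alternating between $K$ and $K'$. Each change of $\alpha$ preserves the inclusions already obtained.

So $K\cong K'$ if and only if there is a ladder whose size is below a computable bound. This can be decided by a finite search.
\end{proof}

\section{Consequences and examples}\label{sec:consequences}

We use two results of Huang. If $\Ga$ has weak type II, then $\Ga^e\setminus(lk(u)\cap lk(u'))$ is connected for all distinct non-adjacent vertices $u,u'$ \cite[Section 3.2]{H2}. If $\Ga$ has weak type I, then every isomorphism $\Ga^e\to\La^e$ carries $\Ga$ into a translate of $\La$ \cite[Section 3.3]{H2}.

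\begin{proof}[Proof of Corollary \ref{cor:types}]
(1) Consider the finite irreducible subsets $A$ of the ultrapower of $\Ga^e$. Join them as in Definition \ref{def:completion}, and mark those with $|A|\ge2$. Send $A$ to the smallest parabolic subgroup of $\sG$ containing it. This subgroup has irreducible type, because a conjugate of a generator in a product of parabolic subgroups lies in one factor. The map is onto $\D(\sG)$, and it preserves marks and their absence. Two vertices $a,a'$ are adjacent exactly when their parabolic subgroups are orthogonal, so by minimality the map preserves adjacency and non-adjacency. Thus $\Ga^e$ determines $\red\D(\sG)$. By Proposition \ref{prop:reduced} it determines $\wh\Ga^e$, and Theorem \ref{thm:main} applies.

(2) We must recover $\Ga^e$ from $\wh\Ga^e$. Call a vertex or a hyperplane \emph{original} if its label is a singleton, and \emph{added} otherwise. Weak type II implies $lk(s)^\perp=\{s\}$ for all $s\in\Ga$. So the original vertices of $\wh\Ga^e$ are exactly those with no twin other than themselves. Call original vertices $a,b$ \emph{linked} if there is no added vertex $t$ for which they lie in different components of $\wh\Ga^e\setminus lk(t)$. These notions are preserved by any isomorphism $\alpha:\wh\Ga^e\to\wh\La^e$.

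Any two vertices of $\Ga^e\subset\wh\Ga^e$ are linked. To see this, let $t$ be added. If $P_t$ misses $G$, then the first edge of a shortest path from $G$ to $P_t$ belongs to an added vertex $t'$ with $lk(t)\cap\Ga^e\subset lk(t')$. So in all cases $lk(t)\cap\Ga^e\subset lk(gt_Sg^{-1})$ for some $g\in G$ and $|S|\ge2$. This link lies in $lk(u)\cap lk(u')$, where $u,u'$ are the $g$-conjugates of two non-adjacent vertices of $S$. By Huang's first result, $\Ga^e\setminus lk(t)$ is connected.

If $a,b$ are linked, then no added hyperplane separates $P_a$ from $P_b$. Collapse the original hyperplanes of $\wh G$, so that the cosets of $G$ become vertices, and apply Helly's property. We find that every finite pairwise linked set lies in a translate of $\Ga^e$. Moreover, a vertex $b$ linked to all of $\Ga$ lies in $\Ga^e$. Otherwise an added hyperplane would separate $1$ from $P_b$ and so cross $P_s$ for every $s\in\Ga$, which is impossible.

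After a translation we may thus assume $\alpha\Ga\subset\La^e$. The last observation, applied to $\Ga$, gives $\La^e\subset\alpha\Ga^e$. Applied to $\La$, it then gives $\alpha\Ga^e\subset\La^e$. So $\Ga^e\cong\La^e$. The converse is (1).

(3) By (2) and Huang's second result, each of $\Ga$ and $\La$ embeds in the other as a full subgraph. So they are isomorphic.
\end{proof}

\begin{example}\label{ex:stretch}
Let $\Ga$ be a pentagon and a hexagon glued along the closed star of a vertex. Let $\La$ be a pentagon and two hexagons glued in the same way. Both groups are one-ended and have no transvections. The last example of \cite{H2} shows that $\Ga^e\cong\La^e$, and uses stretch factors to show that $G(\Ga)$ and $G(\La)$ are not quasi-isometric. By Corollary \ref{cor:types} (1), all their asymptotic cones are isometric.
\end{example}

\begin{example}
The completion cannot be omitted from Theorem \ref{thm:main}. Let $\Ga$ be a pentagon, and let $\La$ be the disjoint union of $\Ga$ and a point. Then $\Ga^e$ is connected and $\La^e$ is not. However, $\wh\Ga$ already has isolated vertices, and $\wh\La$ differs from it only by having more of them. So $\wh\Ga^e\cong\wh\La^e$, and the one-ended group $G(\Ga)$ has the same cone as $G(\Ga)*\Z$.
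\end{example}

\end{document}
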